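\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,parskip}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{exm}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\CP}{\mathbf{CP}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Hom}{Hom}

\title[Lattice polygons and Lagrangian pinwheels]{Lattice polygons and Lagrangian pinwheels\\ in del Pezzo surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Evans and Smith proved that disjoint Lagrangian pinwheels in $\CP^2$ are governed by Markov triples. We extend their classification to all monotone del Pezzo surfaces. Pinwheels of given types embed disjointly if and only if the corresponding Wahl singularities occur together on a del Pezzo degeneration, and this happens if and only if the types occur on distinct edges of a lattice polygon in an explicit mutation class. In degree $d$ the largest number of disjoint pinwheels is exactly $12-d$. We also show that, for an arbitrary symplectic form on a rational surface with $c_1^2\geq 0$, every collection of disjoint pinwheels comes from a projective surface with Wahl singularities.
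\end{abstract}

\maketitle

\section{Introduction}

\begin{dfn}
Write $u\wedge e$ for the determinant of $u,e\in\RR^2$. A \emph{T-segment} is an oriented segment from $u$ to $u+pe$, where $u,e\in\ZZ^2$ are primitive and $p=u\wedge e>0$. It has \emph{direction} $e$, \emph{height} $p$ and \emph{type} $(p,q)$, where $q$ is the residue defined by $e\equiv qu\bmod p$. We identify the types $(p,q)$ and $(p,-q)$. A \emph{T-polygon} is a convex polygon whose boundary, traversed anticlockwise, is a concatenation of T-segments. The segments on any one edge share a type, called the type of the edge.
\end{dfn}

The cones over the edges of a T-polygon $P$ define a toric surface $X_P$ with ample anticanonical class. An edge made of $m$ segments of type $(p,q)$ gives a singularity $\frac{1}{mp^2}(1,mpq-1)$. By Hacking and Prokhorov \cite[Proposition 3.1]{HP}, $X_P$ has a $\QQ$-Gorenstein smoothing. This is a del Pezzo surface whose Euler characteristic is the number of segments, and we say that $P$ \emph{belongs to} $X$ if the smoothing is diffeomorphic to $X$. Kasprzyk, Nill and Prince \cite[Theorem 6]{KNP} proved that, for each of the ten del Pezzo manifolds, the polygons belonging to it form one class under change of lattice basis and the mutations recalled in Section \ref{sct:mutation}. For $\CP^2$ these are the triangles of the planes $\CP(a^2,b^2,c^2)$ with $a^2+b^2+c^2=3abc$.

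The Wahl singularity $\frac1{p^2}(1,pq-1)$ has a smoothing whose Milnor fibre is a rational homology ball $B_{p,q}$, with Lagrangian skeleton the \emph{pinwheel} $L_{p,q}$. In the language above, the main theorem of Evans and Smith \cite[Theorem 1.2]{ES} says that disjoint pinwheels in $\CP^2$ have the types of distinct edges of one Markov triangle. They raise the question of the other del Pezzo surfaces in \cite[Remark 1.9]{ES}.

Later work has treated particular pinwheels or particular ambient spaces. Lagrangian real projective planes $L_{2,1}$ in rational surfaces are studied in \cite{BLW,SS,Ad}. Adaloglou and Hauber \cite{AH} determine when $L_{p,1}$ embeds, in certain homology classes, in the two surfaces of degree $8$. Adaloglou, Brendel, Evans, Hauber and Schlenk \cite{ABEHS} reprove the Evans--Smith theorem and show that a pinwheel in $\CP^2$ is unique up to Hamiltonian isotopy, and \cite{ABH} deals with pinwheels in $B_{p,q}$. Here we solve the existence problem for any number of pinwheels, of any types, in every monotone del Pezzo surface.

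\begin{thm}\label{thm:main}
Let $X$ be a del Pezzo surface of degree $d$ with its monotone symplectic form. Let $N\geq1$ and let $(p_i,q_i)$, $i=1,\ldots,N$, be coprime pairs with $p_i\geq2$. The following are equivalent (Corollary \ref{cor:AB} and Theorem \ref{thm:BC}).
\begin{enumerate}
\item[A.] There are pairwise disjoint Lagrangian pinwheels $L_{p_i,q_i}\subset X$.
\item[B.] There is a projective surface $W$ with $-K_W$ ample, whose singularities are exactly $N$ points of types $\frac1{p_i^2}(1,p_iq_i-1)$, and whose $\QQ$-Gorenstein smoothing is diffeomorphic to $X$.
\item[C.] Some T-polygon belonging to $X$ has $N$ distinct edges of types $(p_i,q_i)$.
\end{enumerate}
These conditions force $N\leq 12-d$, and this bound is attained for every $X$ (Theorem \ref{thm:sharp}).
\end{thm}

The passage from symplectic to algebraic geometry does not need monotonicity. Call a symplectic $4$-manifold \emph{rational} if it is diffeomorphic to $S^2\times S^2$ or to some $\CP^2\#k\overline{\CP}{}^2$.

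\begin{thm}\label{thm:kahler}
Let $(X,\omega)$ be a rational symplectic $4$-manifold with $c_1^2\geq0$. Let $(M,\omega_M)$ be its rational blow-up along a nonempty collection of disjoint pinwheels, and let $D\subset M$ be the resulting union of chains of spheres. After an isotopy of $D$ through symplectic divisors, there is an integrable complex structure, compatible with $\omega_M$, for which $D$ is holomorphic. Contracting $D$ gives a projective surface $W$ with Wahl singularities on which $[\omega]$ is an ample real class, and $W$ has a $\QQ$-Gorenstein smoothing diffeomorphic to $X$.
\end{thm}

\begin{cor}
Let $X$ be the smooth manifold underlying a del Pezzo surface of degree $d$.
\begin{enumerate}
\item[A.] If $L_{p,q}$ has a Lagrangian embedding in $X$ for some symplectic form, then it has one for the monotone form.
\item[B.] If $d\leq4$ then every $L_{p,q}$ embeds for the monotone form. If $d\geq5$ then infinitely many $L_{p,q}$ embed for no symplectic form.
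\end{enumerate}
\end{cor}
\begin{proof}
Part A follows from Lemma \ref{lma:single} and Theorem \ref{thm:main}. Urz\'ua and Z\'u\~niga \cite[Theorems 1.9 and 1.10]{UZ} show that every Wahl singularity occurs in a $\QQ$-Gorenstein degeneration of del Pezzo surfaces of degree $d\leq4$, and that infinitely many occur in no such degeneration with $d\geq5$. Their first statement gives embeddings for some symplectic form (Section \ref{sct:blowup}). Part B now follows from part A and Theorem \ref{thm:main}.
\end{proof}

\begin{rmk}
The quadrilateral with vertices $(-25,4)$, $(0,-1)$, $(9,68)$, $(154,1257)$ is a T-polygon belonging to $S^2\times S^2$. Accordingly the monotone quadric contains disjoint copies of $L_{5,1}$, $L_{3,1}$, $L_{29,7}$ and $L_{179,43}$. It never contains five disjoint pinwheels.
\end{rmk}

\begin{rmk}
The bound $N\leq12-d$ fails without monotonicity: Example \ref{exm:eight} has eight disjoint pinwheels in degree $5$.
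\end{rmk}

\begin{rmk}
The implications C $\Rightarrow$ B $\Rightarrow$ A are standard constructions; compare Vianna's almost toric fibrations \cite{Vianna}. The content of Theorem \ref{thm:main} lies in their converses. On the algebraic side, B $\Rightarrow$ C is due to Hacking and Prokhorov \cite{HP} for $d=9$. Urz\'ua and Z\'u\~niga \cite{UZ} classify the individual Wahl singularities in each degree, and construct toric degenerations of their models with one singular point. Degenerations of Hirzebruch surfaces are studied in \cite{Zuniga}. The algebraic version of the inequality $N\leq12-d$ is Prokhorov's \cite{Prokhorov}.
\end{rmk}

\begin{rmk}
The closest predecessors of Theorem \ref{thm:kahler} are the theorems of Li--Mak \cite{LM} and Li--Ning \cite{LN}, which we use. They concern connected divisors and give a K\"ahler model after deforming the symplectic form. In \cite{LN2}, Li and Ning treat the three disjoint chains which resolve a weighted projective plane, under a hypothesis on areas.
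\end{rmk}

As in \cite{Khod,BLW,AH,ABEHS}, our proof takes place in the rational blow-up. The class $-K_M-D$ has Seiberg--Witten index exactly $2c_1(X)^2$, whatever the number and types of the pinwheels. This is the symplectic counterpart of the estimate $h^0(-K_W)\geq K_W^2+1$ exploited in \cite{Manetti,HP}. It yields a connected anticanonical pseudoholomorphic curve containing $D$, and hence a K\"ahler model. The same curve allows us to deform away all unwanted negative curves, so that $[\omega_M]$ becomes a K\"ahler class. In the monotone case the anticanonical curve can be chosen to be a cycle. We develop this cycle to a convex spiral in the plane, and close up the spiral to a polygon by inserting one segment at a time.

\subsection*{Outline}
Section \ref{sct:pin} recalls the rational blow-up and states the symplectic results that we quote. Section \ref{sct:curves} proves Theorem \ref{thm:kahler} and the equivalence of A and B. Section \ref{sct:polygons} proves the equivalence of B and C and the sharpness of the bound.

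\section{Pinwheels and rational blow-ups}\label{sct:pin}

\subsection{The rational blow-up}\label{sct:blowup}

A \emph{symplectic divisor} is a finite union of closed embedded symplectic surfaces which meet positively and transversely, without triple points. It can be isotoped through symplectic divisors until it is \emph{orthogonal}, meaning that all intersections are symplectically orthogonal \cite[Lemma 2.3]{Gompf}. We identify homology with cohomology by Poincar\'e duality.

Pinwheels are defined in \cite[Definition 2.3]{ES}. Khodorovskiy \cite{Khod} showed that, after a small perturbation, disjoint pinwheels $L_{p_i,q_i}\subset X$ have disjoint neighbourhoods modelled on $B_{p_i,q_i}$. Let $V$ be the complement of these neighbourhoods. The \emph{rational blow-up} $(M,\omega_M)$ is the union of $V$ with neighbourhoods of $N$ orthogonal chains of symplectic spheres, whose union we call $D$. The chain replacing $B_{p,q}$ has self-intersections $-b_1,\ldots,-b_s$, where $[b_1,\ldots,b_s]$ is the Hirzebruch--Jung expansion of $p^2/(pq-1)$. These numbers satisfy $\sum b_j=3s+1$.

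The inverse operation is Symington's \emph{rational blow-down} \cite{Sym}; see also \cite[Section 9.2]{Evans}. It applies to the minimal resolution of any projective surface $W$ with Wahl singularities, equipped with any K\"ahler form, and produces a symplectic manifold containing the corresponding disjoint pinwheels. If $W$ has a $\QQ$-Gorenstein smoothing, the smoothing is diffeomorphic to this manifold.

The gluing is along rational homology spheres, so $H^2(X;\RR)$ is the orthogonal complement in $H^2(M;\RR)$ of the components of $D$. Writing $K=K_M$, we have
\begin{equation}\label{eq:classes}
K_X=K+\Delta,\qquad [\omega]=[\omega_M]+\Theta,
\end{equation}
where $\Delta$ and $\Theta$ are supported on $D$. The coefficients of $\Delta$ are the negatives of the discrepancies of the Wahl singularities, so they lie in $(0,1)$. The coefficients of $\Theta$ are positive, because $D$ is negative definite and $\Theta$ pairs negatively with each of its components.

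\begin{lma}\label{lma:index}
The class $A=-K-D$ satisfies $A\cdot(A-K)=2K_X^2$.
\end{lma}
\begin{proof}
Let $r$ be the number of components of $D$. The formula $K^2=2\chi+3\sigma$ gives $K^2=K_X^2-r$. Adjunction and $\sum b_j=3s+1$ give $K\cdot D=r+N$ and $D\cdot(K+D)=-2N$. Therefore
\[A\cdot(A-K)=2K^2+2K\cdot D+D\cdot(K+D)=2K_X^2.\qedhere\]
\end{proof}

\subsection{Rational manifolds and symplectic divisors}

A closed symplectic $4$-manifold with $b_1=0$ and $K\cdot[\omega]<0$ is rational \cite{Liu,OO}. Every rational symplectic manifold contains an embedded symplectic sphere of nonnegative square \cite{LL}. Two monotone forms on a del Pezzo manifold are symplectomorphic up to scale; see \cite{Salamon}. We also use the light cone lemma: when $b^+=1$, two classes in the closure of one component of the positive cone pair nonnegatively, and they pair positively if both are nonzero and one has positive square.

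In the next three statements $(M,\omega_M)$ is any rational symplectic manifold. Given a compatible almost complex structure $J$, an \emph{effective $J$-divisor} is a finite, possibly empty, sum of irreducible $J$-holomorphic curves with positive integer multiplicities.

\begin{thm}[Taubes \cite{Taubes}, with wall-crossing \cite{LLwall}]\label{thm:SW}
Let $E\in H^2(M;\ZZ)$ satisfy $E\cdot(E-K)\geq0$. For every compatible $J$, one of the classes $E$ and $K-E$ is represented by an effective $J$-divisor.
\end{thm}

\begin{thm}[{\cite[Theorem 1.3]{LM}, \cite[Theorem 1.8]{LN}}]\label{thm:LMN}
Let $\Gamma\subset M$ be a connected orthogonal symplectic divisor such that either $K+\Gamma=0$ or $[\omega_M]\cdot(K+\Gamma)<0$. Then $\omega_M$ can be joined, through symplectic forms which are nondegenerate on the components of $\Gamma$, to a K\"ahler form for a complex structure in which $\Gamma$ is holomorphic.
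\end{thm}

\begin{thm}[{\cite[Theorem 1.2.12]{MO}}]\label{thm:MO}
Let $D\subset M$ be an orthogonal symplectic divisor. Suppose that $\omega'$ is cohomologous to $\omega_M$ and is joined to it through symplectic forms which are nondegenerate on the components of $D$. Then there is such a path with constant cohomology class.
\end{thm}

\section{Curves in the rational blow-up}\label{sct:curves}

\subsection{Standing notation}

Let $X$, $M$ and $D$ be as in Theorem \ref{thm:kahler}, and put $d=K_X^2\geq0$ and $A=-K-D$. Fix an $\omega_M$-compatible almost complex structure $J$ for which $D$ is holomorphic. No genericity is required of $J$.

Both $-K_X$ and $[\omega]$ are positive on a symplectic sphere of nonnegative square in $X$. Since $K_X^2\geq0$, the light cone lemma gives $K_X\cdot[\omega]<0$. By \eqref{eq:classes},
\[K\cdot[\omega_M]=K_X\cdot[\omega]-\Delta\cdot[\omega_M]<0.\]
As $b_1(M)=0$, the manifold $M$ is rational.

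\subsection{An anticanonical divisor}

\begin{lma}\label{lma:effective}
The class $A$ is represented by a nonzero effective $J$-divisor.
\end{lma}
\begin{proof}
The class $[\omega]=[\omega_M]+\Theta$ vanishes on the components of $D$. It is positive on all other $J$-curves, by positivity of intersections. Since $[\omega]\cdot(K-A)=2[\omega]\cdot K_X<0$, the class $K-A$ is not effective. Lemma \ref{lma:index} and Theorem \ref{thm:SW} show that $A$ is effective. It is nonzero because $[\omega]\cdot A>0$.
\end{proof}

Adding $D$ gives an effective $J$-divisor $Z>D$ in the class $-K$. The next lemma holds for any rational symplectic manifold and any compatible almost complex structure.

\begin{lma}\label{lma:connected}
Let $Z$ be an effective $J$-divisor in the class $-K$ which is not a single curve of multiplicity one.
\begin{enumerate}
\item[(a)] If $0<Z'<Z$ then $Z'\cdot(Z-Z')\geq2$.
\item[(b)] The support of $Z$ is connected, and its components are embedded spheres.
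\item[(c)] If $Z$ is not reduced, its support is a symplectic divisor whose dual graph is a tree.
\item[(d)] If $Z$ is reduced, it is a cycle with normal crossings, or two simply tangent spheres, or three pairwise transverse spheres through one point.
\end{enumerate}
\end{lma}
\begin{proof}
The integer $Z'\cdot(Z-Z')=-Z'\cdot(K+Z')$ is even. If it were at most zero, Theorem \ref{thm:SW} would make one of $K+Z'=-(Z-Z')$ and $-Z'$ effective. Both have negative area, so (a) holds. Part (b) follows from (a) and the adjunction formula.

Consider the graph with a vertex for each component, in which distinct components $C,C'$ are joined by $C\cdot C'$ edges. If $Z'$ is a reduced subdivisor, spanning $a$ vertices and $b$ edges, then $Z'\cdot(K+Z')=2(b-a)$. When $Z$ is not reduced, (a) applies to every such $Z'$ and gives $b<a$. So the graph is a tree, and in particular there are no tangencies or triple points. When $Z$ is reduced, each component satisfies $C\cdot(Z-C)=2$, so the graph is a cycle. This leaves the possibilities in (d).
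\end{proof}

\subsection{Integrable complex structures}

A \emph{K\"ahler model} will mean a complex structure on $M$ for which $D$ is holomorphic, and which has a K\"ahler form joined to $\omega_M$ through symplectic forms nondegenerate on the components of $D$. Its canonical class is $K$. Since $b_1=0$ and $b^+=1$, it is projective and
\[H^1(\OO)=H^2(\OO)=H^0(\Omega^1)=0.\]
In particular we may identify line bundles with their Chern classes.

\begin{lma}\label{lma:model}
There is a K\"ahler model in which $A$ is effective.
\end{lma}
\begin{proof}
Let $\Gamma\supset D$ be the support of $Z$. If $Z$ is not reduced, then $\Gamma$ is a connected symplectic divisor and $K+\Gamma=-(Z-\Gamma)$ has negative area. If $Z$ is reduced then $K+\Gamma=0$. In the last two cases of Lemma \ref{lma:connected}(d), a $C^1$-small push of one component off the special point turns $\Gamma$ into a cycle with positive transverse intersections. (At a tangency, one curve is a graph $w=az^2+O(|z|^3)$ over the other with $a\neq0$, and we add a small constant near $z=0$.)

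Make $\Gamma$ orthogonal and apply Theorem \ref{thm:LMN}. The preliminary moves carry $D$ through symplectic divisors, so we can undo their effect on $D$ by an ambient isotopy, pulling back the forms and the complex structure. In the resulting model the class of each component of $Z$ is represented by a holomorphic curve. Hence $A=Z-D$ is effective.
\end{proof}

\begin{lma}\label{lma:generic}
There is a K\"ahler model with $h^0(A)\geq d+1$ in which every irreducible curve $C\not\subset D$ of negative square is a smooth rational $(-1)$-curve.
\end{lma}
\begin{proof}
Start from the model of Lemma \ref{lma:model}, and write $T$ for its tangent sheaf. The group $H^2(T(-D))$ is dual to $H^0(\Omega^1(-A))\subset H^0(\Omega^1)=0$. The inclusion $T(-D)\subset T(-\log D)$ has cokernel supported on curves, so $H^2(T(-\log D))=0$. The pair $(M,D)$ therefore has a versal deformation $(M_t,D_t)$ over a ball $U$ \cite{Kawamata}. After shrinking $U$, the Kodaira--Spencer map onto $H^1(T_{M_t}(-\log D_t))$ is surjective for every $t$. The family of pairs is smoothly trivial and K\"ahler forms persist under small deformation, so we may assume that every fibre is a K\"ahler model. On the central fibre $h^0(K-A)=h^0(-D-2A)=0$. By semicontinuity, Riemann--Roch and Lemma \ref{lma:index}, we may also assume that $h^0(A)\geq d+1$ on every fibre.

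For $c\in H^2(M;\ZZ)$, the set $U_c\subset U$ where $c$ is effective is closed and analytic. Choose $t$ outside all those $U_c$ which differ from $U$. We work on $M_t$ and drop the subscript. Let $C\not\subset D$ be irreducible with $C^2<0$, so that $|C|=\{C\}$.

If $C\cdot(C+K)\geq0$, then $K+C$ is effective by Riemann--Roch. Then $C\sim D+A+(K+C)$ is equivalent to an effective divisor containing $D$, which is impossible. So $C$ is smooth and rational.

By the choice of $t$, the class of $C$ is effective on all fibres. Its line bundle has $h^0=1$ at $t$, and hence near $t$. By Grauert's theorem $C$ extends to a family of curves over a neighbourhood of $t$. Since the Kodaira--Spencer map is surjective, the obstruction map
\[o\colon H^1(T(-\log D))\to H^1(N_C)\]
is zero, where $N_C$ is the normal bundle. On the other hand, consider the sequence
\[0\to T(-\log C)(-D)\to T(-D)\to N_C(-D)\to0.\]
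The $H^2$ of its first term is dual to $H^0(\Omega^1(\log C)(-A))\subset H^0(\Omega^1(\log C))$. The last group vanishes by the residue sequence, as $H^0(\Omega^1)=0$ and $[C]\neq0$. Thus $H^1(T(-D))$ surjects onto $H^1(N_C(-D))$. This in turn surjects onto $H^1(N_C)$, because $C\cap D$ is finite. The composite factors through $o$, so $H^1(N_C)=0$. Hence $C^2=-1$.
\end{proof}

\subsection{The projective surface}

\begin{proof}[Proof of Theorem \ref{thm:kahler}]
Take the model of Lemma \ref{lma:generic}, with its K\"ahler form $\omega_1$. The class $[\omega_M]$ has positive square, and we check that it is positive on every irreducible curve. This is clear for components of $D$. A $(-1)$-curve has nonzero Gromov invariant, and $\omega_1$ is a deformation of $\omega_M$, so its class has positive $\omega_M$-area. For curves of nonnegative square we use the light cone lemma, since $[\omega_M]$ and $[\omega_1]$ lie in the same component of the positive cone.

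By the Nakai--Moishezon criterion for real classes \cite{CP}, there is a K\"ahler form $\omega'$ in the class $[\omega_M]$. The segment from $\omega_1$ to $\omega'$ consists of K\"ahler forms, so Theorem \ref{thm:MO} applies to $\omega'$. Moser's argument gives an isotopy $\phi_s$ with $\phi_1^*\omega'=\omega_M$ such that each $\phi_s^{-1}(D)$ is an $\omega_M$-symplectic divisor. Pulling back the complex structure by $\phi_1$ proves the first assertion.

By Artin's criterion, $D$ can be contracted to give a projective surface $W$ with Wahl singularities. The class $[\omega]=[\omega_M]+\Theta$ is orthogonal to $D$, has positive square, and is positive on all other curves. So it descends to an ample real class on $W$. For the smoothing we argue as in \cite[Proposition 3.1]{HP}. The local-to-global obstructions lie in $H^2(T_W)$, which is dual to $\Hom(T_W,\OO(K_W))$. As $-K_W$ is effective, this group injects into $\Hom(T_W,\OO_W)=H^0(M,\Omega^1)=0$. So $W$ has a $\QQ$-Gorenstein smoothing, which is diffeomorphic to the rational blow-down $X$.
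\end{proof}

\begin{cor}\label{cor:AB}
Conditions A and B of Theorem \ref{thm:main} are equivalent.
\end{cor}
\begin{proof}
Normalise so that $[\omega]=-K_X$. Then Theorem \ref{thm:kahler} shows that A implies B. Conversely, let $\pi\colon M\to W$ be the minimal resolution of a surface as in B. It has a K\"ahler class of the form $-\pi^*K_W-\Theta$ with $\Theta$ exceptional. By \eqref{eq:classes} the rational blow-down is monotone. It is diffeomorphic, and therefore symplectomorphic, to $X$, and it contains the required pinwheels.
\end{proof}

\begin{lma}\label{lma:single}
If $N=1$ and $d\geq1$, then the surface $W$ constructed above has $-K_W$ ample, whatever the form $\omega$.
\end{lma}
\begin{proof}
The pullback $H=-K-\Delta$ of $-K_W$ satisfies $H^2>0$ and $H\cdot[\omega_M]>0$. So it is positive on curves of nonnegative square. Let $C$ be a $(-1)$-curve. If $C\cdot D\geq2$ then, as $D$ is a single chain, $(C+D)\cdot(K+C+D)\geq0$. By Riemann--Roch, $K+C+D=C-A$ is effective, and so $h^0(C)\geq h^0(A)\geq2$. This is absurd. Hence $C\cdot D\leq1$ and $H\cdot C=1-\Delta\cdot C>0$.
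\end{proof}

\section{Polygons}\label{sct:polygons}

\subsection{Anticanonical cycles}

The following lemma says that $K_W$ has a $1$-complement. Such results appear in \cite[Theorem 7.1]{HP} and \cite{Prokhorov}; we give a short direct proof for Wahl singularities.

\begin{lma}\label{lma:cycle}
Let $W$ be as in Theorem \ref{thm:main} B, with minimal resolution $M$ and exceptional divisor $D$. Then $|{-K_M}|$ contains a normal crossing cycle of smooth rational curves $Z>D$.
\end{lma}
\begin{proof}
The surface $M$ is rational, and the pullback $H=-K-\Delta$ of $-K_W$ is nef with $H^2=d\geq1$. Since $H\cdot(K-A)=-2d<0$, Riemann--Roch and Lemma \ref{lma:index} give $\dim|A|\geq d$. Let $Z$ be the sum of $D$ and a general member of $|A|$, and let $S_1,\ldots,S_m$ be the components of the moving part of this member. By Bertini's theorem they have multiplicity one in $Z$. They have nonnegative square, and by Lemma \ref{lma:connected} they are smooth and rational.

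If $m=1$ then $\dim|A|=S_1^2+1$. Otherwise the moving part is composed with a pencil and $\dim|A|\leq m$. In both cases
\[\sum_i(S_i^2+1)\geq d=H\cdot Z\geq\sum_iH\cdot S_i=\sum_i(S_i^2+2-\Delta\cdot S_i).\]
So one of the $S_i$, say $S$, has $\Delta\cdot S\geq1$. The coefficients of $\Delta$ are less than $1$, so $D\cdot S\geq2$.

Suppose that $Z$ is not reduced, so that its support is a tree. Then $S$ meets two different components of $D$. Since $S\cdot(Z-S)=2$, these have multiplicity one and $S$ meets nothing else. Therefore $Z-S=Z_1+Z_2$, where $Z_1$ and $Z_2$ are disjoint and $Z_1\cdot S=1$. This gives $Z_1\cdot(Z-Z_1)=1$, contrary to Lemma \ref{lma:connected}(a).

So $Z$ is reduced. The system $|S|$ has no base points, because $H^1(\OO_M)=0$ and $\OO_S(S)$ is globally generated. Replacing $S$ by a general member of $|S|$ excludes the last two cases of Lemma \ref{lma:connected}(d).
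\end{proof}

\subsection{Spirals}

We work in the universal cover of $\RR^2\setminus\{0\}$, with real-valued angle $\theta$; linear operations refer to the underlying vectors. Let $G$ be the group of all lifts of elements of $SL(2,\ZZ)$, and let $\tau\in G$ be the rotation through $2\pi$. For primitive $v\in\ZZ^2$ put
\[T_v(x)=x+(x\wedge v)v,\]
and lift $T_v$ to $G$ so that it fixes the rays through $\pm v$. A T-segment with direction $e$ runs from $u$ to $T_eu$.

\begin{dfn}
A \emph{spiral} with period $n\geq1$ and monodromy $\mu\in G$ is a sequence $(u_j)_{j\in\ZZ}$ in the cover, with $u_{j+n}=\mu u_j$, such that:
\begin{itemize}
\item $0<\theta(u_{j+1})-\theta(u_j)<\pi$, and the segment from $u_j$ to $u_{j+1}$ is a T-segment, say of direction $e_j$ and height $p_j$;
\item the numbers $c_j=(e_{j-1}\wedge e_j)/p_{j-1}p_j$ are nonnegative and not all zero.
\end{itemize}
The points $u_j$ with $c_j>0$ are its \emph{corners}. They divide the spiral into \emph{edges}, which we consider modulo $\mu$.
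\end{dfn}

A spiral with monodromy $\tau$ is closed, locally convex and winds once around the origin. It is therefore the boundary of a T-polygon with $n$ segments.

The linear function $\ell_j(x)=(x\wedge e_j)/p_j$ equals $1$ at $u_j$ and $u_{j+1}$. Evaluation at $u_j$ and $e_j$ shows that
\begin{equation}\label{eq:bend}
\ell_{j-1}(x)-\ell_j(x)=c_j\,(x\wedge u_j).
\end{equation}

\begin{lma}\label{lma:turn}
Given a spiral, every nonzero vector is a nonnegative combination of $e_{j-1}$ and $e_j$ for some $j$.
\end{lma}
\begin{proof}
We first show that $\theta(u_j)\to\infty$. Otherwise these angles increase to a limit $\theta_\infty$, and $\mu$ fixes the ray at angle $\theta_\infty$. Rotation through $\pi$ is central in $G$, so $\mu$ also fixes the ray at angle $\theta_\infty-\pi$. No orbit of $\mu$ crosses this ray, so all the $u_j$ lie strictly between the two rays. In particular $u_i\wedge u_j\geq1$ whenever $i<j$. The $c_j$ are periodic, nonnegative and not all zero, so \eqref{eq:bend} shows that $\ell_j(u_0)\to-\infty$ as $j\to\pm\infty$. Hence $\ell_0(u_{\pm mn})=\ell_{\mp mn}(u_0)<0$ for large $m$. But $u_0$ is a positive combination of $u_{-mn}$ and $u_{mn}$, and $\ell_0(u_0)=1$. This is a contradiction.

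Lift $e_j$ so that its angle lies in $(\theta(u_j),\theta(u_j)+\pi)$. The angle of $e_{j-1}$ lies in the same interval. So the angles of the $e_j$ are nondecreasing, grow in steps smaller than $\pi$, and tend to infinity. The lemma follows.
\end{proof}

The next operation is a lattice version of Symington's nodal slide \cite{Sym2}; compare the slidings of \cite{UZ}.

\begin{lma}\label{lma:insert}
Let $(u_j)$ be a spiral with period $n$ and monodromy $\mu$, and let $v$ be primitive. For a suitable $j$, the points
\begin{equation}\label{eq:insert}
u_j,\ T_vu_j,\ T_vu_{j+1},\ \ldots,\ T_vu_{j+n}=T_v\mu u_j
\end{equation}
form one period of a spiral with period $n+1$ and monodromy $T_v\mu$. Distinct edges of the old spiral give distinct edges, of the same types, of the new one.
\end{lma}
\begin{proof}
Choose $j$ such that $v$ is a nonnegative combination of $e_{j-1}$ and $e_j$. Then $u_j\wedge v>0$, so the first step in \eqref{eq:insert} is a T-segment with direction $v$. It increases the angle by less than $\pi$, by our choice of lift of $T_v$. The other steps are images of old segments under $T_v$, which preserves types and determinants.

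Extend \eqref{eq:insert} periodically using $T_v\mu$. The direction preceding $v$ is $(T_v\mu)^{-1}T_ve_{j+n-1}=e_{j-1}$, and the direction following it is $T_ve_j$. The two new determinants are
\[e_{j-1}\wedge v\geq0,\qquad v\wedge T_ve_j=v\wedge e_j\geq0.\]
If $u_j$ was a corner, at least one of them is positive. So we obtain a spiral, and no two old edges merge.
\end{proof}

\subsection{The spiral of a cycle}

In this subsection $W$ is any rational projective surface with at worst Wahl singularities whose minimal resolution $M$ has an anticanonical cycle $Z>D$ of smooth rational curves. Number the components $Z_i$ periodically by $i\in\ZZ$, with period $r$. As in \cite[Section 1]{GHK}, develop $Z$ to a sequence of vectors satisfying
\begin{equation}\label{eq:develop}
w_i\wedge w_{i+1}=1,\qquad w_{i-1}+w_{i+1}=-Z_i^2\,w_i.
\end{equation}
Lift them so that each step increases $\theta$ by less than $\pi$. There is a unique $\mu\in G$ with $w_{i+r}=\mu w_i$. Let $(C_j)$ be the subsequence of components outside $D$, of period $n$, and let $(u_j)$ be the corresponding subsequence of $(w_i)$.

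The curves $C_j$ and $C_{j+1}$ are either adjacent or separated by one Wahl chain, and each chain occurs once in a period. In the first case the segment from $u_j$ to $u_{j+1}$ is a T-segment of height $1$. In the second case the two vectors span the toric cone of the singularity. In suitable coordinates they are $(p^2,1-pq)$ and $(0,1)$, so the segment has direction $(-p,q)$ and type $(p,q)$.

\begin{lma}\label{lma:convex}
If $-K_W$ is ample, then $(u_j)$ is a spiral with a corner at every $u_j$.
\end{lma}
\begin{proof}
The pullback $H=Z-\Delta$ of $-K_W$ is the unique combination of the $Z_i$ which has coefficient $1$ on each $C_j$ and is orthogonal to the components of $D$. By \eqref{eq:develop}, its coefficient on a component $Z_i$ between $C_j$ and $C_{j+1}$ is therefore $\ell_j(w_i)$. If $C_j=Z_i$, then \eqref{eq:develop} and \eqref{eq:bend} give
\[0<H\cdot C_j=\ell_{j-1}(w_{i-1})+Z_i^2+\ell_j(w_{i+1})=\ell_{j-1}(w_{i-1})-\ell_j(w_{i-1})=c_j.\qedhere\]
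\end{proof}

\begin{lma}\label{lma:factor}
Let $X$ be the rational blow-down of $(M,D)$. There are primitive vectors $v_1,\ldots,v_k$ such that:
\begin{enumerate}
\item[(a)] $\mu=T_{v_k}^{-1}\cdots T_{v_1}^{-1}\tau$ and $n+k=\chi(X)$;
\item[(b)] $X$ is spin if and only if some homomorphism $\eps\colon\ZZ^2\to\ZZ/2$ satisfies
\begin{equation}\label{eq:spin}
\eps(u_j)=1,\quad \eps(e_j)=0,\quad \eps(v_s)=0\qquad\text{for all }j,s.
\end{equation}
\end{enumerate}
\end{lma}
\begin{proof}
By \cite[Proposition 1.3]{GHK}, after blowing up some nodes of $Z$ we reach a pair $(Y,Z_Y)$ which is obtained from a smooth toric surface $\bar Y$ by $k$ successive blow-ups at smooth points of the boundary, with $Z_Y$ the strict transform of the toric boundary. Blowing up a node inserts $w_i+w_{i+1}$ into the developed sequence, and changes neither $\mu$ nor the $u_j$. So we now use $Z_i$, $w_i$ and $r$ for the cycle $Z_Y$.

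(a) The developed sequence $(\bar w_i)$ of $\bar Y$ consists of the rays of its fan, and has monodromy $\tau$. Suppose that at some stage we blow up a smooth point of the $i$th component, whose current vector is $v=w_i$. Its self-intersection drops by one. We may keep $w_{i-r},\ldots,w_i$, and then $w_{i+1}$ becomes $w_{i+1}+w_i=T_v^{-1}w_{i+1}$. So the monodromy is multiplied on the left by $T_v^{-1}$. This defines $v_1,\ldots,v_k$ and proves the formula for $\mu$.

Each of the $k$ blow-ups increases the Euler characteristic of the complement of the boundary by one, so $\chi(M\setminus Z)=k$. The image of $Z$ in $W$ has Euler characteristic $n$. Thus $\chi(X)=\chi(W)=n+k$.

(b) If $p$ is even then $B_{p,q}$ is not spin, since its first Chern class generates $H^2(B_{p,q};\ZZ)=\ZZ/p$ \cite[Lemma 2.13]{ES}. If all $p_j$ are odd, then $H^2(X;\ZZ/2)\to H^2(V;\ZZ/2)$ is injective. Hence $X$ is spin if and only if all $p_j$ are odd and $K_W$ is divisible by $2$ in $H^2(V;\ZZ)=\Cl(W)$.

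The group $\Cl(W)$ is the quotient of $\Pic Y$ by the components of $Z_Y$ other than the $C_j$. So $K_W$ is divisible by $2$ exactly when there is a relation $\sum a_iZ_i=0$ in $\Pic Y\otimes\ZZ/2$ in which every $C_j$ has coefficient $1$. Now $\Pic Y=\Pic\bar Y\oplus\ZZ^k$. By the usual presentation of $\Pic\bar Y$, the relations are precisely those with $a_i=\eps(\bar w_i)$, where $\eps\colon\ZZ^2\to\ZZ/2$ is a homomorphism vanishing on the $\bar w_i$ of all components on which a point was blown up.

If $\eps(v)=0$ then $\eps\circ T_v=\eps$. By induction on the blow-ups, the last condition on $\eps$ is therefore equivalent to $\eps(v_s)=0$ for all $s$, and it implies $\eps(w_i)=\eps(\bar w_i)$ for all $i$. Thus $K_W$ is divisible by $2$ if and only if some $\eps$ has $\eps(v_s)=0$ and $\eps(u_j)=1$ for all $s,j$. For such an $\eps$, the number $p_j=u_j\wedge e_j$ is odd if and only if $\eps(e_j)=0$. Indeed $p_j\eps(e_j)=\eps(u_{j+1}-u_j)=0$, while $\eps(e_j)=0$ makes $u_j$ and $e_j$ independent modulo $2$.
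\end{proof}

\begin{thm}\label{thm:BC}
Conditions B and C of Theorem \ref{thm:main} are equivalent.
\end{thm}
\begin{proof}
Assume B. Lemmas \ref{lma:cycle} and \ref{lma:convex} give a spiral with $N$ distinct edges of types $(p_i,q_i)$. Apply Lemma \ref{lma:insert} with $v=v_k,v_{k-1},\ldots,v_1$ in turn. By Lemma \ref{lma:factor}(a) the result has monodromy $\tau$. It is a T-polygon $P$ with $\chi(X)$ segments, and it still has $N$ distinct edges of the given types.

Let $X'$ be the del Pezzo manifold to which $P$ belongs. Then $\chi(X')=\chi(X)$, so it is enough to show that $X'$ is spin if and only if $X$ is. Let $W'$ be the toric surface defined by the cones over the individual segments of $P$. It is the crepant M-resolution of $X_P$, so it has only Wahl singularities and its rational blow-down is diffeomorphic to $X'$ \cite{BC}. Lemma \ref{lma:factor}(b) applies to $W'$ with $k=0$, and its sequence $(u_j)$ is our final spiral. It remains to see that \eqref{eq:spin} is unaffected by each insertion. An insertion moves one vector $v$ from the list of the $v_s$ to the list of directions, so $\eps(v)=0$ is required both before and after. A homomorphism which kills $v$ and the remaining $v_s$ is invariant under $T_v$ and under both monodromies. By \eqref{eq:insert}, the other conditions on it are then the same before and after. So $X'\cong X$, and C holds.

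Now assume C. The singularity of $X_P$ at an edge with $m$ segments of type $(p,q)$ is $\{xy=z^{mp}\}\subset\frac1p(1,-1,q)$. At the $N$ chosen edges deform it to $xy=z^{mp}+tz^p$, which has a single singular point, of type $\frac1{p^2}(1,pq-1)$. At the other edges smooth it. By \cite[Proposition 3.1]{HP} there are no local-to-global obstructions, and the $\QQ$-Gorenstein deformation space of $X_P$ is smooth. We obtain a surface $W$ with the required singularities and with the same smoothing as $X_P$. Ampleness of the anticanonical class is an open condition, so B holds.
\end{proof}

A polygon belonging to $X$ has $\chi(X)=12-d$ segments, so condition C implies $N\leq12-d$.

\subsection{Mutations and the number of pinwheels}\label{sct:mutation}

Let $P$ be a T-polygon with segments of directions $e_j$ and heights $p_j$, $j=1,\ldots,n$. Fix $i$, and let $u^*$ be a vertex at which $x\wedge e_i$ takes its minimum value $-p_i'$ on $P$. To \emph{mutate} at the $i$th segment, delete it, apply $T_{e_i}^{-1}$ to the arc from its endpoint to $u^*$, and close up with the segment from $T_{e_i}^{-1}u^*$ to $u^*$. The new segment has direction $-e_i$ and height $p_i'$. The other heights are unchanged, and the other directions become $e_j+\max(e_i\wedge e_j,0)e_i$. So the matrix $(e_j\wedge e_l)$ changes by quiver mutation. Measuring the width of $P$ gives
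\begin{equation}\label{eq:width}
p_i+p_i'=\tfrac12\sum_jp_j\,|e_i\wedge e_j|.
\end{equation}

We use the following results of Warkentin \cite[Theorem 3.2 and Lemma 2.5]{Warkentin}. Every connected quiver with infinite mutation class can be mutated to a so-called \emph{fork}. A fork has at least two arrows between any two vertices, and it has a distinguished vertex, its \emph{point of return}. Mutation at any other vertex $i$ gives a fork with point of return $i$.

\begin{thm}\label{thm:sharp}
Every monotone del Pezzo surface $X$ of degree $d$ contains $12-d$ disjoint pinwheels $L_{p_i,q_i}$ with all $p_i\geq2$.
\end{thm}
\begin{proof}
For $\CP^2$ use the Markov triple $(2,5,29)$. So let $4\leq n=12-d\leq11$.

The sum $\sum p_j$ is unbounded on the polygons belonging to $X$. Suppose instead that it is maximal at $P$. Then $p_i'\leq p_i$ for all $i$, which says that $-P\subset P$. So $P=-P$ and $p_i'=p_i$. A mutation of $P$ is then also maximal, and hence also centrally symmetric. But its numbers of segments with directions $e_i$ and $-e_i$ differ by two, a contradiction.

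The directions determine the polygon. Indeed $T_{e_n}\cdots T_{e_1}$ fixes the initial point of the first segment. This product is not the identity, because all the $T_e$ map to the same generator of $SL(2,\ZZ)^{\mathrm{ab}}=\ZZ/12$ and $0<n<12$. So it determines that primitive vector up to sign, and the sign is fixed by $p_1>0$. If the numbers $e_j\wedge e_l$ were bounded, there would be only finitely many tuples of directions up to $SL(2,\ZZ)$, and $\sum p_j$ would be bounded. Hence the quiver has infinite mutation class. It is connected, since the $e_j$ span the plane.

Choose a polygon whose quiver is a fork. For any such polygon, \eqref{eq:width} gives $p_i'\geq\sum_{j\neq i}p_j-p_i$. First mutate at a segment of least height among those other than the point of return. Its new height is at least $1+(n-3)p_i\geq2$. Then mutate, one after another, at the segments of height $1$. Each acquires height at least $n-2\geq2$. The point of return always has height at least $2$, so we never mutate at it, and the quiver remains a fork. At the end all heights are at least $2$ and no two segments are parallel. Condition C of Theorem \ref{thm:main} now holds with $N=n$.
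\end{proof}

This completes the proof of Theorem \ref{thm:main}.

\begin{exm}\label{exm:eight}
The vectors
\[(1,0),\ (16,9),\ (12,7),\ (8,5),\ (4,3),\ (0,1)\]
are joined in order by one T-segment of type $(3,1)$ and four of type $(2,1)$. Perform the corresponding toric modification in local coordinates at a smooth point of $\CP(2^2,5^2,29^2)$. The result is a projective surface with $b_2=5$ and eight Wahl singularities. On its minimal resolution, take a K\"ahler class close to the pullback of the anticanonical class of the weighted projective plane. The rational blow-down has $b_1=0$, $b_2=5$ and $K\cdot[\omega]<0$, so it is diffeomorphic to $\CP^2\#4\overline{\CP}{}^2$. It contains eight disjoint pinwheels, whereas the monotone form allows only seven.
\end{exm}

\end{document}
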